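# A uniform Myers-type theorem and shrinking Ricci solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the sum of the Ricci tensor of a complete Riemannian $n$-manifold and some Lie derivative of the metric has a positive lower bound. We prove that the fundamental group, which is known to be finite, has a nilpotent subgroup of class at most $n$, with at most $n$ generators, whose index is bounded in terms of $n$ alone. No bound on the vector field is assumed. The result covers all complete shrinking Ricci solitons.

## §0. Introduction

Myers's theorem on the fundamental group has a counterpart for the condition
$$\mathcal L_wg+\mathrm{Ric}\ \ge\ c\,g,\tag1$$
where $w$ is a smooth vector field and $c>0$ is a constant. For compact $M$, on which (1) just means $\mathcal L_wg+\mathrm{Ric}>0$, Derdzinski [7] showed that $\pi_1M$ has finitely many conjugacy classes. Finiteness of $\pi_1M$ was then proved by Fernández-López and García-Río [8] in the compact case and by Wylie [21] in the complete case. For gradient fields it goes back to X.-M. Li [17]. We show that, in a given dimension, only very special finite groups occur.

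Manifolds are assumed connected. Let us say that a group has *cyclic length at most $n$* if it has a central series with at most $n$ factors, all cyclic. Such a group is nilpotent of class at most $n$, and each of its subgroups is generated by $n$ elements.

**Theorem 1.** *For every $n$ there is a constant $C(n)$ with the following property. If a complete Riemannian $n$-manifold $(M,g)$ satisfies (1) for some smooth vector field $w$ and some $c>0$, then the finite group $\pi_1M$ has a subgroup of index at most $C(n)$ and cyclic length at most $n$.*

A subgroup of index less than a prime $p$ maps onto $H_1(M,\mathbf Z_p)$. Hence:

**Corollary 2.** *Under the same assumptions, every subgroup of $\pi_1M$ is generated by at most $n+\log_2C(n)$ elements, and $\dim H_1(M,\mathbf Z_p)\le n$ for all primes $p>C(n)$.*

For $w=0$, Theorem 1 is due to Kapovitch and Wilking [13]. The weighted versions of their results known to us involve a bound on the potential [12] or a finite synthetic dimension [6], and the constants depend on these data. Theorem 1 cannot be reduced to the case $w=0$ by changing the metric: W.-Q. Li [16], using work of Reiser and Tripaldi [18], found closed manifolds that satisfy (1) but admit no metric with $\mathrm{Ric}\ge0$. Nor can the subgroup be required to be abelian, in view of the nine-dimensional examples of Bruè, Naber and Semola [3].

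Equality in (1) defines *shrinking Ricci solitons*. For gradient ones, Chow and Lu [5] bound $|\pi_1M|$ in terms of the dimension and the entropy. Theorem 1 and Corollary 2 require no entropy bound.

The flexibility found in [16], [18] makes it natural to ask whether finiteness of $\pi_1M$ is the only obstruction to (1). It is not. Every finite group, for instance $\mathbf Z_2^k$ with $k$ large, is the fundamental group of a closed manifold of any given dimension $n\ge4$. Thus:

**Corollary 3.** *In each dimension $n\ge4$ there are closed manifolds with finite fundamental group which carry no pair $(g,w)$ with $\mathcal L_wg+\mathrm{Ric}>0$.*

We derive Theorem 1 from a statement that also allows $c=0$.

**Theorem 4.** *Let $(M,g)$ be a complete Riemannian $n$-manifold with $\mathcal L_wg+\mathrm{Ric}\ge0$. Assume that the diffusion generated by $\Delta-2w$ has an invariant probability measure, as is always the case for compact $M$. Then every finite group $\Gamma$ acting freely on $M$ by isometries preserving $w$ has a subgroup of index at most $C(n)$ and cyclic length at most $n$.*

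Volume comparison with constants depending only on $n$ is unavailable here. The dimension enters instead through the Fisher information of the heat kernel (§1). In §2 we attach to each representation a time scale, and show that it varies little over most of $M$. This leads to representations of bounded dimension (§3), to which Jordan's theorem applies (§4).

## §1. An entropy estimate

In §§1–3 we use the assumptions of Theorem 4, and $\mu$ is the invariant probability measure. Let $X_t$ be the diffusion generated by $\Delta-2w$, and let $P_tf(x)=\mathbf E_xf(X_t)$.

The following facts are standard on a complete manifold satisfying (1) with any real $c$; see [1] and [20, Chapter 2]. The diffusion has infinite lifetime and a smooth positive transition density. The damped parallel transport $W_t:T_xM\to T_{X_t}M$, defined by $W_0=\mathrm{Id}$ and $DW_t/dt=-(\mathrm{Ric}+2\nabla w)W_t$, satisfies
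$$dP_tf(v)=\mathbf E_x\,df(W_tv),\qquad |W_tv|\le e^{-ct}|v|,\tag2$$
for bounded $C^1$ functions $f$ with bounded gradient. For now $c=0$.

Let $f$ be a vector-valued function which is bounded or has heat kernels as components. If $\Phi\ge0$ is smooth and convex on an open convex set containing the values of $f$, then
$$P_t\Phi(f)-\Phi(P_tf)=\int_0^tP_\sigma\big[\Phi''(P_{t-\sigma}f)(\nabla P_{t-\sigma}f,\nabla P_{t-\sigma}f)\big]\,d\sigma.\tag3$$
This is Itô's formula for the martingale $P_{t-\sigma}f(X_\sigma)$, the localization being removed by Jensen's inequality and Fatou's lemma.

Put $V_tf=P_t|f|^2-|P_tf|^2$. For $0<s\le t$, (3) gives $V_s(P_{t-s}f)=2\int_0^sP_\sigma|\nabla P_{t-\sigma}f|^2d\sigma$. By (2), the integrand is nondecreasing in $\sigma$. Therefore
$$2t|\nabla P_tf|^2\le V_tf,\qquad V_tf\le2tP_t|\nabla f|^2,\qquad V_s(P_{t-s}f)\le\frac st\,V_tf.\tag4$$
By approximation, the first and third inequalities hold for all bounded measurable $f$. The second one and (2) hold at $x$ for bounded $f\in H^1_{\rm loc}$ with $P_t|\nabla f|^2(x)<\infty$, since completeness provides cutoff functions. Summing over coordinates, we may let $f$ in (4) take values in a Hilbert space.

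The first inequality shows that $P_tf\to\int f\,d\mu$ as $t\to\infty$ for bounded $f$. So $\mu$ is unique, and hence $\Gamma$-invariant. It has a smooth positive density. Let $p_t(x,y)$ be the kernel of $P_t$ relative to $\mu$. For subgroups $N'\subset N$ of $\Gamma$ we set
$$p^N_t(x,y)=\frac1{|N|}\sum_{\gamma\in N}p_t(x,\gamma y),\qquad D_N(t)=2t\iint\frac{|\nabla_xp^N_t|^2}{p^N_t},$$
$$r_t=\frac{p^{N'}_t}{p^N_t},\qquad \beta_{N',N}(t)=\frac12\iint|p^{N'}_t-p^N_t|.$$
Double integrals refer to $\mu\times\mu$, and $p^N_t$ is the kernel of $M/N$. We write $\mathbf P,\mathbf E$ for the process with initial law $\mu$, and $\mathbf r_t=r_t(X_0,X_t)$.

**Lemma 5.** *The functions $D_N$ are nonincreasing, and $0\le D_N\le D_{N'}\le n$. For $0<s<t$, the random variable $Z=\mathbf r_t/\mathbf r_s$ satisfies $\mathbf EZ=1$ and*
$$\mathbf E(Z-1-\log Z)=J,\qquad\text{where}\quad J=\int_s^t\big(D_{N'}(\sigma)-D_N(\sigma)\big)\frac{d\sigma}{2\sigma}.\tag5$$

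*Proof.* For $v\in T_xM$, the number $G_t(v)=\int|d_xp_t(v)|^2p_t^{-1}d\mu(y)$ is the least constant such that $|dP_tf(v)|^2\le G_t(v)V_tf(x)$ for all bounded $f$. By (4), $2tG_t(v)\le|v|^2$ and
$$|dP_tf(v)|^2\le G_s(v)\,V_s(P_{t-s}f)(x)\le \frac st\,G_s(v)\,V_tf(x).$$
Thus $tG_t\le sG_s$. Applying this to $M/N$, taking traces and integrating, we see that $D_N$ is nonincreasing and at most $n$.

The average of $p^{N'}_t$ over $N$ is $p^N_t$, and $\nabla_x\log p_t^N$ is $N$-invariant in $y$. Expanding the square therefore gives
$$2t\iint p^{N'}_t|\nabla_x\log r_t|^2=D_{N'}(t)-D_N(t).$$
Apply (3), over the time $t-s$, to $\Phi(a,b)=a\log(a/b)-a+b$ and $f=(p_s^{N'}(\cdot,y),p^N_s(\cdot,y))$. Integration in $x$ and $y$ yields $\mathbf E\log\mathbf r_s-\mathbf E\log\mathbf r_t=J$. Both terms are finite, since $r_s,r_t\le|N|$. Finally, the Markov property and averaging over $N'$ give
$$\mathbf EZ=\iint p^N_s(x,z)\,[P_{t-s}r_t(x,\cdot)](z)=\iint p^N_tr_t=1.\qquad\square$$

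With $\beta=\beta_{N',N}$ and any $a>0$, it follows that
$$(\log a-2)\,\mathbf P(\mathbf r_s\ge a,\ \mathbf r_t\le2)\le J,\qquad\mathbf P(\mathbf r_t>2)\le2\beta(t),\qquad\beta(s)-\beta(t)\le\sqrt{J/2}.\tag6$$
The first relation is Markov's inequality for $Z-1-\log Z\ge0$. The second holds because $\beta(t)=\mathbf E(1-1/\mathbf r_t)_+$. The same formula gives $\beta(s)-\beta(t)\le\mathbf E(1-Z)_+$, and the third relation then follows from Pinsker's inequality.

Also, for subgroups $N_0\supset\dots\supset N_m$ and times $t_0\ge\dots\ge t_{m-1}>0$,
$$\sum_{i=0}^{m-1}\big(D_{N_{i+1}}(t_i)-D_{N_i}(t_i)\big)\le n,\tag7$$
since $D_{N_{i+1}}(t_i)\le D_{N_{i+1}}(t_{i+1})$.

## §2. A gradient estimate

Fix a subgroup $N\subset\Gamma$ and a nonzero finite-dimensional unitary representation $\rho$ of $N$ without nonzero invariant vectors. A measurable map $u$ from $M$ to the space of $\rho$ is *equivariant* if $u(\gamma y)=\rho(\gamma)u(y)$ for $\gamma\in N$. Define $\theta_t=\theta^\rho_t$ by
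$$1-\theta_t(x)=\min\big\{P_t|u-\xi|^2(x):\ u\text{ equivariant},\ \xi\text{ a constant unit vector}\big\}.\tag8$$
To compute the minimum, associate with $x,y,t$ the probability distribution
$$\kappa(\gamma)=\frac{p_t(x,\gamma y)}{|N|\,p^N_t(x,y)}$$
on $N$, and put $\hat\kappa(\rho)=\sum_\gamma\kappa(\gamma)\rho(\gamma)$. Then
$$P_t|u-\xi|^2(x)=\int p^N_t\sum_\gamma\kappa(\gamma)\,|u(y)-\rho(\gamma)^*\xi|^2\,d\mu(y).$$
For given $\xi$ the minimizer is the equivariant map $u=\hat\kappa(\rho)^*\xi$. It has $|u|\le1$, and
$$\theta_t(x)=\max_{|\xi|=1}\int p^N_t\,|\hat\kappa(\rho)^*\xi|^2\,d\mu(y)\ \le\ \int|p_t-p^N_t|\,d\mu(y).\tag9$$
The inequality uses $\sum_\gamma\rho(\gamma)=0$. As one may restrict (8) to $|u|\le1$, the function $\theta_t(x)$ is continuous and, by (4), Lipschitz in $x$ with constant $4/\sqrt{2t}$.

Optimizing (8) over $\xi$ and over multiples of $u$ shows that $\theta_t$ is the best constant in
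$$|P_tu|^2\le\theta_t\,P_t|u|^2\qquad\text{for bounded equivariant }u.\tag{10}$$
Hence $\theta^{\rho\oplus\rho'}=\max(\theta^\rho,\theta^{\rho'})$, and restricting $\rho$ to a subgroup cannot decrease $\theta$. If $\gamma\in\Gamma$ normalizes $N$, conjugating $\rho$ by $\gamma$ replaces $\theta_t$ with $\theta_t\circ\gamma$. In particular, $\theta_t$ is $N$-invariant.

For $s<t$, apply (10) at time $s$ to $P_{t-s}u$, where $u$ is extremal at $(x,t)$. By (4),
$$\theta_t\le\theta_s\Big(\theta_t+\frac st(1-\theta_t)\Big).$$
So $\theta_t$ is nonincreasing in $t$. It tends to $1$ as $t\to0$, since the action is free, and to $0$ as $t\to\infty$, by (9) and (4). The last display now shows that there is a unique time $\tau=\tau^\rho(x)$ with $\theta_\tau(x)=1/2$, and that
$$\theta_t\le\tau/t,\qquad1-\theta_t\le t/\tau\qquad\text{for all }t>0.\tag{11}$$

We will control the dependence of $\tau$ on $x$ by the quadratic forms
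$$R_t(v)=\min_Y\ \mathbf E_x|W_tv-Y(X_t)|^2,\qquad v\in T_xM,$$
where $Y$ ranges over $N$-invariant measurable vector fields. The minimizer is a conditional expectation taken on $M/N$, so that $|Y|\le|v|$. It is essential that $R_t$ does not depend on $\rho$.

**Lemma 6.** *For $0<a<b$, the function $h=\int_a^b\theta_t\,dt/t$ satisfies*
$$|dh(v)|^2\le8\int_a^bR_t(v)\,t^{-2}dt$$
*at almost every $x$, for all $v\in T_xM$.*

*Proof.* For almost every $(x,t)$, both $d\theta_t$ and $\partial_t\theta_t$ exist at $x$. Fix such a pair. Let $(u_\varepsilon,\xi_\varepsilon)$ be a minimizer in (8) at $(x,t+\varepsilon)$. The first inequality in (4) gives, at $x$,
$$P_t|P_\varepsilon u_\varepsilon-\xi_\varepsilon|^2+2\varepsilon P_t|\nabla P_\varepsilon u_\varepsilon|^2\le1-\theta_{t+\varepsilon}.$$
The first term is at least $1-\theta_t$. Hence $P_\varepsilon u_\varepsilon$ remains bounded, as $\varepsilon\to0$, in the space $H^1$ of the measure $p_t(x,\cdot)\mu$. A weak subsequential limit of $(P_\varepsilon u_\varepsilon,\xi_\varepsilon)$ is a minimizer $(u,\xi)$ at $(x,t)$ with
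$$|u|\le1,\qquad2P_t|\nabla u|^2(x)\le|\partial_t\theta_t(x)|.$$

We have $P_t|u-\xi|^2\ge1-\theta_t$ everywhere, with equality at $x$. So, by (2),
$$-d\theta_t(v)=2\,\mathrm{Re}\,\mathbf E_x\big\langle u(X_t)-\xi,\ du(W_tv)\big\rangle.$$
By minimality, $u-\xi$ is orthogonal in $L^2(p_t(x,\cdot)\mu)$ to all equivariant maps. These include $du(Y)$ for any bounded $N$-invariant field $Y$. We may therefore replace $W_tv$ by $W_tv-Y(X_t)$. As $|u-\xi|\le2$, we obtain
$$|d\theta_t(v)|^2\le16\,R_t(v)\,P_t|\nabla u|^2(x)\le8\,|\partial_t\theta_t(x)|\,R_t(v).$$
The assertion follows from the Cauchy–Schwarz inequality and $\int_a^b|\partial_t\theta_t|\,dt\le1$. $\square$

Below, $\mathrm{Var}$ is the variance relative to $\mu$, and $\mathrm{Ent}\,F=\int F\log F\,d\mu-\big(\int F\,d\mu\big)\log\int F\,d\mu$.

**Lemma 7.** *Let finitely many bounded, Lipschitz, $N$-invariant real functions $f_i$ satisfy $\sum_i|df_i(v)|^2\le\Lambda\int_a^bR_s(v)s^{-2}ds$ for all $v$ at almost every point. Then*
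$$\sum_i\mathrm{Var}\,f_i\le2n\Lambda\log(b/a),\qquad\sum_i\mathrm{Ent}\,f_i^2\le4n\Lambda\log(b/a).$$

*Proof.* We work on $M/N$. For a unit vector $v$ at $x$, let $Y_t=\mathbf E_x[W_tv\,|\,X_t]$ and $Q_t=\mathbf E_x|Y_t|^2\le1$. Write $W_{t+s}=W_{t,t+s}W_t$. The Markov property gives $Y_{t+s}=\mathbf E_x[W_{t,t+s}Y_t\,|\,X_{t+s}]$. Using $Y_{t+s}$ as a competitor in the definition of $R_s$, we get
$$\mathbf E_xR_s(Y_t)\le\mathbf E_x|W_{t,t+s}Y_t-Y_{t+s}|^2=\mathbf E_x|W_{t,t+s}Y_t|^2-Q_{t+s}\le Q_t-Q_{t+s}.$$
Thus $\int_0^\infty\mathbf E_xR_s(Y_t)\,dt\le s$, and so
$$\sum_i\int_0^\infty\mathbf E_x|df_i(Y_t)|^2dt\le\Lambda\log(b/a).$$
By (2),
$$|dP_tf_i(v)|^2\le\mathbf E_x|df_i(Y_t)|^2,\qquad|dP_t(f_i^2)(v)|^2\le4P_t(f_i^2)(x)\ \mathbf E_x|df_i(Y_t)|^2.$$
Sum over an orthonormal basis of vectors $v$ and integrate in $x$ and $t$. It remains to use the identities
$$\mathrm{Var}\,f=2\int_0^\infty\!\!\int|\nabla P_tf|^2d\mu\,dt,\qquad\mathrm{Ent}\,F=\int_0^\infty\!\!\int\frac{|\nabla P_tF|^2}{P_tF}\,d\mu\,dt,$$
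which follow from (3), with $F=f_i^2+\varepsilon$ and $\varepsilon\to0$. $\square$

A first consequence is that, for $0<a<b$,
$$\mu(\tau\le a)\ \mu(\tau\ge b)\ \le\ \frac{64n}{\log(b/a)}.\tag{12}$$
Indeed, we may assume that $K=\log(b/a)\ge4$. By (11), the function $h$ of Lemma 6 is at most $1$ where $\tau\le a$, and at least $K-1$ where $\tau\ge b$. So the left side of (12) is at most $(K-2)^{-2}\,\mathrm{Var}\,h$, while $\mathrm{Var}\,h\le16nK$.

## §3. Representations of bounded dimension

Write $\beta_N=\beta_{\{1\},N}$. This is the mean total variation distance between the laws of the diffusion started at $x$ and at a random point of the orbit $Nx$. It is continuous and nonincreasing in $t$, with limits $1-1/|N|$ at $0$ and $0$ at $\infty$. For $N\ne\{1\}$, let $T_N>0$ be the least $t$ with $\beta_N(t)=1/8$. We set $T_{\{1\}}=0$.

**Lemma 8.** *Let $N'\ne\{1\}$ be normal in $N$. Let $\tau^*$ be the maximum of $\tau^\rho$ over the irreducible representations $\rho$ of $N$ which are nontrivial on $N'$. Then, for all $s,t>0$,*
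$$\beta_{N'}(t)^2\le4\mu(\tau^*>s)+2ns/t.$$

*Proof.* The map $\Psi(x)=\sqrt{p_t(x,\cdot)}$ into the unit sphere of $L^2(\mu)$ is $N$-equivariant, and $|\nabla\Psi|^2=\frac14\mathrm{tr}\,G_t\le n/(8t)$. Let $\Psi'$ be its component orthogonal to the $N'$-invariant functions. It takes values in a Hilbert sum of representations $\rho$ of the stated kind. At points where $\tau^*\le s$, (10) and (4) give
$$\tfrac12P_s|\Psi'|^2\le V_s\Psi'\le ns/(4t).$$
Hence
$$\int|\Psi'|^2d\mu=\int P_s|\Psi'|^2d\mu\le\mu(\tau^*>s)+ns/(2t).$$
For $\gamma\in N'$ we have $\frac12\|\Psi^2-(\gamma\Psi)^2\|_{L^1}\le|\Psi-\gamma\Psi|\le2|\Psi'|$. Averaging over $\gamma$ gives $\beta_{N'}(t)\le2\int|\Psi'|\,d\mu$. $\square$

Take $N'=N$. By (9), $\mu(\tau^*\ge T_N)\le4\beta_N(T_N)=1/2$. For $\lambda>1$, (12) then gives $\mu(\tau^*\ge\sqrt\lambda\,T_N)\le256n/\log\lambda$. Lemma 8, with $s=\sqrt\lambda\,T_N$ and $t=\lambda T_N$, yields the uniform decay
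$$\beta_N(\lambda T_N)\le33\sqrt{n/\log\lambda}.\tag{13}$$

**Lemma 9.** *There are $\lambda_0>1$ and $m_0$, depending only on $n$, such that $m\le m_0$ for every chain $N_0\supset\dots\supset N_m$ of nontrivial subgroups of $\Gamma$ with $\lambda_0T_{N_{i+1}}\le T_{N_i}$ for all $i<m$.*

*Proof.* Choose $\lambda_0$ making the right side of (13) at most $1/32$. Put $T_i=T_{N_i}$ and $\beta=\beta_{N_{i+1},N_i}$. The triangle inequality gives $\beta(T_i)\ge3/32$ and $\beta(\lambda_0T_i)\le2/32$. By (6), some $t_i\in[T_i,\lambda_0T_i]$ satisfies
$$D_{N_{i+1}}(t_i)-D_{N_i}(t_i)\ge\frac1{256\log\lambda_0}.$$
The $t_i$ are nonincreasing, so (7) gives $m\le256\,n\log\lambda_0$. $\square$

**Proposition 10.** *For $0<\varepsilon<1$ there is $b=b(n,\varepsilon)$ with the following property. Every nontrivial normal subgroup $N$ of $\Gamma$ has a set $S$ of classes of nontrivial irreducible representations, invariant under conjugation by $\Gamma$, such that*

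(i) *$\sum_{\rho\in S}\dim\rho\le b$, and $\mu(\tau^\rho\ge T_N/b)\ge1/b$ for each $\rho\in S$;*

(ii) *$T_{N'}\le\varepsilon T_N$ for every normal subgroup $N'$ of $N$ on which all $\rho\in S$ are trivial.*

*Proof.* Put $s=\varepsilon T_N/(1000n)$, and let $\rho$ range over the classes of nontrivial irreducible representations of $N$. We first show that, at most points, only boundedly many $\theta^\rho_s$ are large. We then show that one bounded set of representations serves for most points.

Let $r_t=p_t/p^N_t$. By (6) and (13), $\mathbf P(\mathbf r_t>2)\le10^{-5}$ for $t=\lambda T_N$ and a suitable $\lambda=\lambda(n)$. Since $J\le\frac n2\log(t/s)$, (6) provides $a=a(n,\varepsilon)$ with $\mathbf P(\mathbf r_s>a)\le2\cdot10^{-5}$. Hence the set
$$\Omega=\Big\{x:\ \int_{\{r_s(x,\cdot)>a\}}p_s(x,y)\,d\mu(y)\le\tfrac1{16}\Big\}$$
has measure at least $1-2^{-10}$.

Take $\kappa$ as in §2, at time $s$, and obtain $\kappa'$ by replacing its values greater than $a/|N|$ with $0$. For $x\in\Omega$, (9) and the Plancherel formula give, in the Hilbert–Schmidt norm,
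$$\theta^\rho_s(x)\le2\int p^N_s\,\|\hat\kappa'(\rho)\|^2d\mu(y)+\frac18,\qquad\sum_\rho\dim\rho\ \|\hat\kappa'(\rho)\|^2\le|N|\sum_\gamma\kappa'(\gamma)^2\le a.$$
So, for $x\in\Omega$, the representations with $\theta_s^\rho(x)>1/4$ have total dimension at most $16a$. Let $q$ be the least integer greater than $16a$.

Set $h_\rho=\int_s^{es}\theta^\rho_t\,dt/t$, so that $\theta^\rho_{es}\le h_\rho\le\theta^\rho_s$. List each number $h_\rho(x)$ with multiplicity $\dim\rho$, append $q$ zeros, and let $h_*(x)$ be the $q$-th largest entry. The functions
$$f_\rho=(h_\rho-h_*)_+$$
are Lipschitz, $N$-invariant, and take values in $[0,1]$. At every point of $M$, those $\rho$ with $f_\rho\ne0$ have total dimension less than $q$. Since $h_*\le1/4$ on $\Omega$,
$$f_\rho(x)\ge1/4\qquad\text{whenever }x\in\Omega\text{ and }\tau^\rho(x)>es.\tag{14}$$

Almost everywhere, $dh_*$ equals $0$ or one of the $dh_\rho$, and $df_\rho=0$ where $f_\rho=0$. By Lemma 6, the hypothesis of Lemma 7 holds on the interval $[s,es]$ with $\Lambda=32q$. The numbers $m_\rho=\int f_\rho^2\,d\mu\in[0,1]$ therefore satisfy $\sum_\rho m_\rho\dim\rho\le q$ and
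$$\sum_\rho m_\rho\log\frac1{m_\rho}=\sum_\rho\mathrm{Ent}\,f_\rho^2+\int\sum_\rho f_\rho^2\log\frac1{f_\rho^2}\,d\mu\le128nq+q.$$
Choose $\eta=\eta(n,\varepsilon)\in(0,1)$ with $129nq/\log(1/\eta)\le2^{-14}$, and let
$$S=\{\rho:\ m_\rho\ge\eta\}.$$
This set is $\Gamma$-invariant, since $\mu$ and $h_*$ are, and its total dimension is at most $q/\eta$. If $\rho\in S$, then $\theta^\rho_s\ge f_\rho^2\ge\eta/2$ on a set of measure at least $\eta/2$. On that set $\tau^\rho\ge\eta s/2$, by (11). This proves (i).

Next, $\sum_{\rho\notin S}m_\rho\le2^{-14}$. By (14), the set where $\tau^\rho>es$ for some $\rho\notin S$ has measure at most $2^{-10}+16\cdot2^{-14}=2^{-9}$. For $N'\ne\{1\}$ as in (ii), Lemma 8 now gives
$$\beta_{N'}(\varepsilon T_N)^2\le2^{-7}+2e/1000<1/64,$$
which proves (ii). $\square$

## §4. Proofs of Theorems 1 and 4

Suppose that Theorem 4 fails in dimension $n$. Then there is a sequence of examples, indexed by $j$, in which $\Gamma$ has no subgroup of index at most $j$ and cyclic length at most $n$. We suppress $j$, pass to subsequences freely, and call a quantity *bounded* if it has a bound independent of $j$. It suffices to find subgroups of bounded index and cyclic length at most $n$.

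**Step 1: separating the scales.** Consider a sequence of nontrivial normal subgroups $N\subset\Gamma$. Let $S_l$ be the union of the sets given by Proposition 10 for $\varepsilon=1/2,1/3,\dots,1/l$, and let $N^l$ be the common kernel of its members. The groups $N^l$ decrease with $l$. After a diagonal selection, all the limits
$$a_l=\lim_{j\to\infty}T_{N^l}/T_N\le1/l$$
exist. If they were all positive, we could choose $l_0<l_1<\dots$ with $\lambda_0a_{l_{i+1}}<a_{l_i}$, contradicting Lemma 9 for large $j$. So $a_l=0$ for some $l$.

We start from $N=\Gamma$ and repeatedly replace $N$ by this $N^l$. By Lemma 9 the process terminates. It yields normal subgroups of $\Gamma$,
$$\Gamma=N_0\supset N_1\supset\dots\supset N_m=\{1\},\qquad T_{i+1}/T_i\to0,$$
where $T_i=T_{N_i}$ and $m$ is independent of $j$. Each $N_{i+1}$ is the common kernel of a $\Gamma$-invariant set $\Sigma_i$ of irreducible representations of $N_i$, which satisfies Proposition 10(i) with bounded $b$.

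**Step 2: the factors.** The group $N_i/N_{i+1}$ has a faithful representation of bounded dimension. By Jordan's theorem it has an abelian subgroup of bounded index. A finite group with an abelian subgroup of index $d$ has a characteristic abelian subgroup of index at most $d^2$ [11, Theorem 1.41]. So there is a normal subgroup $A_i$ of $\Gamma$ with $N_{i+1}\subset A_i\subset N_i$, such that $N_i/A_i$ has bounded order and $A_i/N_{i+1}$ is abelian.

The characters of $A_i$ occurring in members of $\Sigma_i$ are bounded in number, are permuted by $\Gamma$, and separate the points of $A_i/N_{i+1}$. Consequently, a subgroup $\Gamma^0\subset\Gamma$ of bounded index acts trivially, by conjugation, on all $N_i/A_i$ and all $A_i/N_{i+1}$.

Fix $i$, assume that the number of these characters is independent of $j$, and label them. By a diagonal selection, each monomial in them with fixed integer exponents is either trivial for all large $j$, or nontrivial for all large $j$. Choose a maximal subfamily $\chi_1,\dots,\chi_k$, where $k=k_i\ge0$, for which every monomial with a nonzero exponent vector is eventually nontrivial. Let
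$$\chi=(\chi_1,\dots,\chi_k):A_i\to(S^1)^k,\qquad B_i=\ker\chi.$$
By maximality, a fixed positive power of each remaining character is a monomial in $\chi_1,\dots,\chi_k$. Hence $B_i/N_{i+1}$ has bounded order. The group $A_i/B_i$ is a product of at most $k_i$ cyclic groups. By Weyl's criterion, the uniform measures on $\chi(A_i)$ converge weakly to the Haar measure of $(S^1)^k$.

**Step 3: the inequality $\sum_ik_i\le n$.** Fix $\delta\in(0,1/5)$ and an $i$ with $k=k_i>0$. Let $s=\alpha T_i$, with $\alpha\in(0,1)$ to be chosen. The positive constants $C_1,C_2,\dots$ may depend on $\delta$, but not on $\alpha$ or $j$.

Suppose that $\chi_l$, $l\le k$, occurs in $\rho\in\Sigma_i$. By Clifford's theorem, the restriction of $\rho$ to $A_i$ is a sum of conjugates of $\chi_l$. Their functions $\tau$, formed for the group $A_i$, all have the same distribution under $\mu$, and their maximum is at least $\tau^\rho$. So $\mu(\tau^{\chi_l}\ge T_i/b)\ge b^{-2}$. By (12), outside a set of measure at most $\delta$ we have $\tau^{\chi_l}\ge T_i/C_1$ for all $l\le k$. There (11) gives $1-\theta^{\chi_l}_s\le C_1\alpha$.

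Choose $(x,y)$ at random with density $p^{A_i}_s$, and then $\gamma\in A_i$ with the distribution $\kappa$ of §2, formed for $A_i$ at time $s$. The pair $(x,\gamma y)$ has the law of $(X_0,X_s)$. By (9), the conditional mean of $|\chi_l(\gamma)-\hat\kappa(\chi_l)|^2$ given $x$ is $1-\theta_s^{\chi_l}(x)$. Thus, with probability at least $1-2\delta$, the point $\chi(\gamma)$ lies in a ball of radius $C_2\sqrt\alpha$ in $\mathbf C^k$ whose center depends only on $(x,y)$.

Such a ball contains no more points of the group $\chi(A_i)$ than the closed ball of twice the radius about the identity. For fixed $\alpha$ and large $j$, it therefore contains a proportion of at most $C_3\alpha^{k/2}$ of them.

Put $r_t=p^{N_{i+1}}_t/p^{A_i}_t$. Given $(x,y)$, the coset $\gamma N_{i+1}$ has probability $r_s(x,\gamma y)/[A_i:N_{i+1}]$. It follows that $\mathbf P(\mathbf r_s<a)\le2\delta+aC_3\alpha^{k/2}$ for every $a>0$. In particular,
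$$\mathbf P\big(\mathbf r_s\ge\delta\,\alpha^{-k/2}/C_3\big)\ge1-3\delta.$$

Averaging does not increase $L^1$ norms, so $\beta_{N_{i+1},A_i}\le\beta_{N_{i+1},N_i}+\beta_{A_i,N_i}\le2\beta_{N_i}$. By (6) and (13), $\mathbf P(\mathbf r_t>2)\le\delta$ for $t=\lambda T_i$ and some $\lambda=\lambda(n,\delta)>1$. The first inequality in (6), together with $D_{N_i}\le D_{A_i}$, gives
$$\int_{\alpha T_i}^{\lambda T_i}\big(D_{N_{i+1}}-D_{N_i}\big)\frac{d\sigma}{2\sigma}\ \ge\ (1-4\delta)\Big(\frac k2\log\frac1\alpha-C_4\Big).$$
Fix $\alpha$ sufficiently small. For large $j$ there is then $t_i\in[\alpha T_i,\lambda T_i]$ with
$$D_{N_{i+1}}(t_i)-D_{N_i}(t_i)\ge(1-5\delta)k_i.$$
When $k_i=0$, this holds with $t_i=T_i$. Since $T_{i+1}/T_i\to0$, the $t_i$ decrease with $i$ once $j$ is large. So (7) gives $(1-5\delta)\sum_ik_i\le n$, and we let $\delta\to0$.

**Step 4: removing the bounded factors.** Take the series formed by the groups $N_i\supset A_i\supset B_i\supset N_{i+1}$, refine each $A_i/B_i$ into $k_i$ cyclic steps, and intersect all terms with $\Gamma^0$. The result is a central series of $G=\Gamma^0$ of bounded length. At most $n$ of its factors are designated as cyclic, and the others have bounded order.

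Suppose that $H\supset H'\supset H''$ are consecutive terms, where $H/H'$ is a designated cyclic factor generated by the class of $h$, and $H'/H''$ is one of the bounded factors. The map $\gamma\mapsto[\gamma,h]H''$ is a homomorphism $G\to H'/H''$. Its kernel $G_1$ has bounded index and contains $H$, and $H/H''$ is central in $G_1/H''$. Intersect the series with $G_1$ and replace $H'$ by $\langle h\rangle H''$. This gives a central series of $G_1$ of the same kind, in which the bounded factor now lies above the cyclic one.

After boundedly many such exchanges, all bounded factors are at the top. The term just below them has bounded index in $\Gamma$ and cyclic length at most $n$. This contradiction proves Theorem 4. $\square$

**Proof of Theorem 1.** Lift $g$ and $w$ to the universal covering. The second inequality in (4), applied to truncations of a distance function, shows that the transition probabilities have finite first moments. By (2) with $c>0$, each $P_t$, $t>0$, acts as a strict contraction on the complete space of probability measures with finite first moment, equipped with the Kantorovich distance. These contractions commute, and so they have a common fixed point $\mu$. The deck group $\pi_1M$ is finite by [21], and Theorem 4 applies to it. $\square$

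## §5. Comments

The bound $n$ on the cyclic length in Theorem 4 is optimal, as the groups $\mathbf Z_p^n$ acting on a flat torus show. We have not determined the optimal length in Theorem 1, but it is at least $n-4$. In fact, connected sums of copies of $S^2\times S^2$ have metrics with $\mathrm{Ric}>0$ [19]. A simply connected principal $T^{n-4}$-bundle over such a sum has an invariant metric with $\mathrm{Ric}>0$ [10], and one may divide it by $\mathbf Z_p^{n-4}$. Lens spaces show that the order of $\pi_1M$ admits no bound in terms of $n$.

Because of the subsequences in §4, our $C(n)$ is not explicit. Iterating Proposition 10 with $\varepsilon=1/\lambda_0$, and then using Lemma 9 and the first two paragraphs of Step 2, one does get a nilpotent subgroup whose index and class have computable bounds. Unlike [13], we do not treat infinite groups or negative lower curvature bounds.

Several ingredients have antecedents. The bound $2tG_t\le g$ appears for super Ricci flows in Bamler's work [2]. The monotonicity of $tG_t$ used in Lemma 5 was proved for Ricci flows by Chow and Koirala [4]; see also [15] for a fixed metric. The quantity $Q_t$ in Lemma 7 is a relative of the heat kernel metric of Gigli and Mantegazza [9]. Descending through scales while a dimension increases, and comparing small-scale structure at distant points, are central ideas of [13]. Lemmas 6 and 7 take over the role played there by the rescaling theorem. Obtaining finite-dimensional representations from analytic estimates is in the spirit of Kleiner's proof [14] of Gromov's polynomial growth theorem.
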